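# Gibbs measures and local height probabilities of the hard hexagon model: a proof of Baxter's solution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Baxter's solution of the hard hexagon model. For every activity $z<z_c=(11+5\sqrt5)/2$ the model has a unique Gibbs measure. For every $z>z_c$ it has three ordered Gibbs measures, whose sublattice densities are given by Baxter's formulas. The partition function per site is Baxter's in both regimes, and the order parameter vanishes at $z_c$ with exponent $1/9$. The proof starts from finite-size transfer matrices and assumes nothing about their thermodynamic limit.

## 1. Introduction

The hard hexagon model is the hard-core gas on the triangular lattice. We represent this lattice as $\mathbb Z^2$ with edge vectors $(1,0),(0,1),(1,1)$. Each site carries a spin $\sigma\in\{0,1\}$, no two neighbours are both occupied, and each occupied site has weight $z$. The three sublattices are the cosets of $\mathbb L=\{(i,j):i+j\in3\mathbb Z\}$. This is the restricted solid-on-solid (SOS) model with crossing parameter $1/5$, and the theory of local height probabilities grew out of it [2].

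Baxter [3, 4] obtained its critical activity, free energy and sublattice densities. His derivation assumes that corner transfer matrices have suitable infinite-volume limits, and that certain limiting functions are analytic. Andrews [1] proved the $q$-series identities involved. Baxter and Pearce [5] found an exact functional equation for the transfer matrix and solved it under assumptions on the zeros of the eigenvalues.

Later methods also take a description of the infinite system as input. This is the case for vertex operators [10, 16, 17]. It is also the case for the Bethe Ansatz computation of Levy-Bencheton and Terras [18], which treats the cyclic SOS model and leaves the restricted one aside. D'Alimonte [9] discusses these gaps and closes them for the polarization of the isotropic six-vertex model, by means of a coupling with FK percolation.

For hard hexagons, the rigorous results known to us concern small or large activity, such as uniqueness for $z<1$ [6] and order for large $z$ [14]. Even the existence of a single transition point is not automatic for hard-core gases, and it is open on $\mathbb Z^d$ [13]. We prove Baxter's results at every activity $z\ne z_c$.

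Put $Q(x)=\prod_{n\ge1}(1-x^n)$ and
$$G(x)=\prod_{n\ge1}\frac1{(1-x^{5n-4})(1-x^{5n-1})},\qquad H(x)=\prod_{n\ge1}\frac1{(1-x^{5n-3})(1-x^{5n-2})}.$$
Write $z=-x(H/G)^5$ with $-1<x<0$ if $z<z_c$, and $z=x^{-1}(G/H)^5$ with $0<x<1$ if $z>z_c$.

**Theorem 1.1.**

*(i) The partition function per site is*
$$\kappa_{\rm hh}=\frac{H^3Q(x^5)^2}{G^2}\prod_{n\ge1}\frac{(1-x^{6n-4})(1-x^{6n-3})^2(1-x^{6n-2})}{(1-x^{6n-5})(1-x^{6n-1})(1-x^{6n})^2}\qquad(z<z_c),$$
$$\kappa_{\rm hh}=x^{-1/3}\,\frac{G^3Q(x^5)^2}{H^2}\prod_{n\ge1}\frac{(1-x^{3n-2})(1-x^{3n-1})}{(1-x^{3n})^2}\qquad(z>z_c).$$

*(ii) For $z<z_c$ there is exactly one Gibbs measure, and its correlations decay exponentially.*

*(iii) For $z>z_c$ the measures on the tori $(\mathbb Z/N\mathbb Z)^2$, $N\in3\mathbb Z$, converge to $\frac13(\mu_0+\mu_1+\mu_2)$. The $\mu_j$ are distinct $\mathbb L$-invariant Gibbs measures, translates of one another, with exponentially decaying correlations. Each has density $\rho+\frac23R$ on one sublattice and $\rho-\frac13R$ on the other two, where*
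$$\rho=z\frac{d}{dz}\log\kappa_{\rm hh},\qquad R=\frac{Q(x)\,Q(x^5)}{Q(x^3)^2}.$$

The modular transformation of $Q$ then gives $R\sim\frac3{\sqrt5}\big(\frac{z-z_c}{5\sqrt5\,z_c}\big)^{1/9}$ as $z\downarrow z_c$.

Several ingredients are borrowed. The weights and the inversion relations are Baxter's, and the functional equation is that of [5]. Estimates showing that the fused term of such an equation is small occur, in Hilbert–Schmidt norm, in [15]. Relative entropy of surface order was studied in [11]. Computing an order parameter from a broken rapidity line is the idea of [17, 10].

Section 2 recalls the face weights. Section 3 controls the whole finite-size spectrum and proves (i). Section 4 takes the thermodynamic limit and reduces (iii) to one two-point function. Section 5 proves uniqueness. Section 6 computes the two-point function from a difference equation, which is solved in Appendix B.

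## 2. The hard hexagon model as a face model

For $-1<t<1$, $t\neq0$, let
$$[u]\propto\sin\frac{\pi u}5\prod_{n\ge1}\Big(1-2t^n\cos\frac{2\pi u}5+t^{2n}\Big),\qquad[1]=1.$$
Thus $[u+5]=[-u]=-[u]$. Set
$$\varphi=[2],\qquad z=\varphi^5,\qquad g(u)=[1+u][1-u].$$
The ranges $t<0$ and $t>0$ correspond bijectively to $z<z_c$ and $z>z_c$ (Appendix A).

Define the imaginary period $i\ell$ by $e^{-2\pi\ell/5}=t$ if $t>0$, and by $e^{-2\pi\ell/5}=t^2$ if $t<0$. Modulo $5$ and $i\ell$, the function $[u]$ vanishes at $0$, and for $t<0$ also at $(5+i\ell)/2$.

Consider a square face with spins $a,c$ at its south-west and north-east corners, and $b,b'$ at the other two. Its weight $W(a,c|b,b';u)$ is symmetric in $a,c$ and in $b,b'$. It vanishes if both ends of a side are occupied, and otherwise
$$W(00|00)=\frac{[2-u]}\varphi,\qquad W(00|01)=\frac{[u]}{\sqrt\varphi},\qquad W(00|11)=\frac{[2+u]}\varphi,$$
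$$W(01|00)=[1+u],\qquad W(11|00)=[1-u].$$

The face operator $X_j(u)$ acts on an admissible path of spins. It changes the spin $b$ at site $j$, with neighbours $a,c$, into $b'$ with weight $W$. These operators satisfy the Yang–Baxter equation [3, 4], and
$$X_j(0)=1,\qquad X_j(u)X_j(-u)=g(u),\tag{2.1}$$
$$W(a,c|b,b';u)=(-\sqrt\varphi)^{a+c-b-b'}\,W(b,b'|a,c;-1-u).\tag{2.2}$$
The shift $u\to u+i\ell$ multiplies $W/[2-u]$ by a fifth root of unity raised to the power $a+c-b-b'$. Over a rectangle of faces this exponent telescopes to the four corners, and over a closed row it sums to zero.

Appendix A gives a function $\kappa(u)$ that is holomorphic and zero-free for $-\frac14\le\Re u\le\frac74$, real for real $u$, and satisfies $\kappa(0)=1$ and
$$\kappa(u)\kappa(-u)=g(u),\qquad\kappa(u)\kappa(3-u)=-g(u+1),\qquad\kappa(u)\kappa(u-1)=[u]\,\kappa(2-u).\tag{2.3}$$
For $t<0$ the ratio $\kappa(u)/[2-u]$ is $i\ell$-periodic. For $t>0$ it is $e^{2\pi u/3\ell}$ times a function with $i\ell$-periodic logarithm. In both cases $\varphi\kappa(1)$ is the product in Theorem 1.1(i). We write $\mathsf w_u=W(\cdot\,;u)/\kappa(u)$.

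In estimates, $c,C$ denote positive constants that are locally uniform in $t$. The sign $\approx$ means equality up to $O(e^{-cN})$.

## 3. The finite-size spectrum

### 3.1 Norm bounds and the functional equation

On the admissible configurations of a ring of $N$ sites, define
$$T(u)_{\sigma',\sigma}=\prod_jW(\sigma_j,\sigma'_{j+1}|\sigma_{j+1},\sigma'_j;u-\xi_j).$$
Each $\xi_j$ is either *direct* ($\Re\xi_j=0$) or *crossed* ($\Re\xi_j=\frac52$), and one of them is $0$. We assume that the number $n^*$ of crossed ones is at most $1$ or equals $N/2$. In the latter case we call the ring *balanced*.

The matrices $T(u)$ commute, and (2.2) gives
$$T(u)^\dagger=(-1)^{n^*}T(-1-\bar u).\tag{3.1}$$
They therefore have a common orthonormal eigenbasis. We normalize them by
$$\tilde T(u)=T(u)\prod_{\rm direct}\kappa(u-\xi_j)^{-1}\prod_{\rm crossed}\kappa(\xi_j-1-u)^{-1}.$$

**Lemma 3.1.** *For $0\le\Re u\le\frac32$ one has $\|\tilde T(u)\|\le3$, and an open row of faces $\mathsf w_u$ of any length has norm at most $C$.*

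*Proof.* If $\Re v\in\frac52\mathbb Z$, then $X_j(v)^\dagger=\pm X_j(-v)$, so $X_j(v)$ is $|g(v)|^{1/2}$ times a unitary matrix. Fixing the spins of one vertical edge splits $T$ into three blocks of a product of face operators. With (3.1) this gives, for $e=0,1$,
$$\|T(u)\|\le3\prod_j|g(u+e-\xi_j)|^{1/2}\qquad\text{if }\Re u+e\in\tfrac52\mathbb Z.\tag{3.2}$$
By (2.3), $\|\tilde T\|\le3$ on the lines $\Re u=0,\frac32$. The norm is $i\ell$-periodic, so the maximum principle applies. For an open row the proof is the same, except that (2.2) leaves a bounded factor at the corners. ∎

The functional equation of [5] reads
$$T(u)T(u-1)=\prod_jg(u-\xi_j)+T(u+2)\prod_j[\xi_j-u].\tag{3.3}$$
We recall its local proof, which allows inhomogeneities. A column of two faces has the matrix
$$\mathsf M_{bb'}=W(a,b'|a',b;v-1)\,W(b,c'|b',c;v).$$
Introduce row vectors $\chi^{ac}$ and column vectors $k^{ac}$ spanning their kernels:
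$$\chi^{00}=(\varphi^{-1/2},1),\quad\chi^{01}=\chi^{10}=-\sqrt\varphi,\quad\chi^{11}=0,$$
$$k^{00}=(1,-\varphi^{-1/2})^{\mathsf T},\quad k^{11}=-\sqrt\varphi,\quad k^{01}=k^{10}=0.$$
For admissible $(a,a')$ and $(c,c')$, identity (A.1) gives
$$\mathsf Mk^{a'a'}=g(v)k^{ac},\qquad\chi^{ac}\mathsf M=[-v]\,W(a,c'|a',c;v+2)\,\chi^{a'c'}.$$
The columns are thus block triangular, and the trace of their product is (3.3).

### 3.2 The dominant eigenvalues

**Proposition 3.1.** *Fix $\ell_0$. There are $q<1$ and $N_0$ such that, for $\ell\le\ell_0$ and $N\ge N_0$, every eigenvalue $\tilde\lambda(u)$ of $\tilde T(u)$ is of one of two kinds:*

- *it is **dominant**, meaning that $\tilde\lambda(u)\approx\zeta$ for $-\frac18\le\Re u\le\frac{13}8$, with $\zeta^3=1$;*
- *or $|\tilde\lambda(u)|\le q$ for $\frac12\le\Re u\le1$.*

*The constants depend only on $\ell_0$.*

*Proof.* Let $\lambda$ be the corresponding eigenvalue of $T$. Set
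$$Y(u)=T(u+2)\prod_j\frac{[\xi_j-u]}{g(u-\xi_j)}.$$
Equations (2.3), (3.1) and (3.3) give
$$\tilde T(u)\tilde T(-\bar u)^\dagger=1+Y(u),\qquad\tilde T(u)\tilde T(3-\bar u)^\dagger=1+Y(u+1).\tag{3.4}$$

The function $Y$ is holomorphic and $i\ell$-periodic in the strips $|\Re u|\le\frac12$ and $|\Re u-\frac52|\le\frac12$. On their boundaries its scalar factor exactly cancels the product in (3.2). Hence $\|Y\|\le3$ in both strips.

On the middle half of either strip, taken modulo $i\ell$, the Green function is bounded below. So an eigenvalue of $Y$ with $k$ zeros in the middle half is at most $3e^{-ck}$ in modulus there.

In the first strip the direct $\xi_j$ supply at least $N/2$ zeros. Thus $Y\approx0$ for $|\Re u|\le\frac14$. By (3.3), $\lambda$ has no zero within distance $\frac14$ of the lines $\Re u=0,-1$.

In the second strip the scalar factor supplies at least $N/2$ zeros if $t<0$ or if the ring is balanced. Otherwise $\lambda(u+2)$ supplies them, provided $\lambda$ has at least $N/2$ zeros in $-1<\Re u<0$. Call $\lambda$ *regular* in all these cases.

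*Regular eigenvalues.* By (3.4), $|\tilde\lambda|\approx1$ on the lines $\Re u=0,\frac32$, and $\tilde\lambda$ has no zero within distance $\frac14$ of them. If it has a zero between these lines, the Green function of that zero gives the second alternative.

If it has none, $\log|\tilde\lambda|$ is harmonic and exponentially small between the lines. By (3.4) this extends to $-\frac14\le\Re u\le\frac74$. So $\tilde\lambda\approx\zeta$ for some $|\zeta|=1$. At $u=1$ the first term of (3.3) vanishes. With (3.1) and the last identity in (2.3), this gives $\tilde\lambda(1)\tilde\lambda(0)=\overline{\tilde\lambda(1)}$. Hence we may take $\zeta^3=1$.

*The other eigenvalues.* Let $t>0$ and $n^*\le1$. We show that $\lambda$ is regular if $|\tilde\lambda(u_0)|>\frac12$ at some point with $\frac12\le\Re u_0\le1$.

Let $m(s)$ be the mean of $\log|\tilde\lambda|$ on the line $\Re u=s$. The function $\log|\tilde\lambda/3|$ is subharmonic and nonpositive for $0\le\Re u\le\frac32$. The Poisson inequality at $u_0$, in the strip $\frac14<\Re u<\frac32$, therefore gives $m(\frac14)\ge-C$. Since $m$ is affine on $[0,\frac14]$ and $m(0)\approx0$, we get $m'(0)=O(1)$.

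Now consider the periodic function $\lambda(u)/\prod_j[2-u+\xi_j]$. By the form of $\kappa$, the mean of its log-modulus has slope $\frac{2\pi}\ell(\frac N3+O(1))$ at $s=0$. By (3.1) it has the opposite slope at $s=-1$. The function has at most one pole in between. Jensen's formula gives $\frac23N+O(1)$ zeros there, so $\lambda$ is regular. ∎

**Proposition 3.2.** *Let $\Re u=\frac34$ or $u=1$. For all $N$ and all large $r$,*
$$\operatorname{Tr}|\tilde T(u)|^{3r}\le C^r\exp(CNe^{-cr}).\tag{3.5}$$
*There are at most $N^C$ dominant eigenvalues. Let $P_\zeta$ project on those close to $\zeta$. If $M/N$ stays in a compact subset of $(0,\infty)$, then in trace norm*
$$\tilde T(u)^M\approx\sum_\zeta\zeta^MP_\zeta.\tag{3.6}$$

*Proof.* For $\Re u=\frac34$, read $\operatorname{Tr}\tilde T(u)^r\tilde T(u)^{\dagger r}$ column by column. Since $-1-\bar u=u-\frac52$, each column is, up to sign, the normalized transfer matrix of a balanced ring of $2r$ sites. Its argument has real part $\frac34$. Its norm is at most $1+Ce^{-cr}$ and its dimension is at most $4^r$. Thus
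$$\operatorname{Tr}|\tilde T(u)|^{2r}\le4^r\exp(CNe^{-cr}),$$
which gives (3.5) on this line.

Subharmonicity in $\frac34\le\Re u\le\frac32$ gives $|\tilde\lambda(1)|^{3r}\le3^r\int|\tilde\lambda|^{2r}d\omega$, for a fixed probability measure $\omega$ on the line $\Re u=\frac34$. This proves (3.5) at $u=1$. For the last assertions take $r$ of order $\log N$ and use Proposition 3.1. ∎

For the homogeneous ring write $\mathsf T=\tilde T(1)$ and $P=\sum_\zeta P_\zeta$, and let $S=T(0)$ be the shift. From the weights,
$$\mathsf T_{\sigma',\sigma}=(\varphi\kappa(1))^{-N}z^{(|\sigma|+|\sigma'|)/2}$$
if the two rows are compatible on the triangular lattice, and $\mathsf T_{\sigma',\sigma}=0$ otherwise.

**Proposition 3.3.** *For large $N\in3\mathbb Z$, the rank of $P$ is $1$ if $t<0$ and $3$ if $t>0$.*

*Proof.* Keep $N$ fixed and move $t$ towards $-1$ or $1$ respectively. Then $\ell$ decreases, so by Proposition 3.1 the singular values of $\mathsf T$ avoid a fixed interval above $q$. The rank of $P$ is therefore constant.

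As $t\to-1$ we have $z\to0$ and $\varphi\kappa(1)\to1$, so $\mathsf T$ tends to the projection on the empty row.

As $t\to1$ we have $z\to\infty$ and $\varphi\kappa(1)\sim z^{1/3}$. For each $M\ge1$, $\operatorname{Tr}|\mathsf T|^{2M}$ then tends to the number of torus configurations with one particle in every triangle, which is $3$. So three singular values tend to $1$ and the others to $0$. ∎

By (3.6), $\operatorname{Tr}\mathsf T^N$ tends to $1$ or $3$ along $3\mathbb Z$. Hence $\kappa_{\rm hh}=\varphi\kappa(1)$, which is Theorem 1.1(i).

## 4. The thermodynamic limit

Let $\mu_{N,M}$ be the measure on the $N\times M$ torus, with $N,M\in3\mathbb Z$ of comparable size. Write $\operatorname{tr}=\operatorname{Tr}/\operatorname{rank}P$, and let $\tau_y$ denote translation by $y$.

A local function $f$ is a finite sum of products of one-row functions. It is therefore represented by an operator $\hat f$, bounded uniformly in $N$, which replaces a number of rows divisible by $3$. Put $\check f=P\hat fP$. Since $\mathsf TP\approx SP$ and $S^3P\approx P$, translations in $\mathbb L$ change $\check f$ by an exponentially small amount.

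Let $y_1,\dots,y_k\in\mathbb L$ lie in rows at mutual distances at least $d$, in increasing order. Apply (3.6) to the largest gap and Proposition 3.1 to the others:
$$\mu_{N,M}(\tau_{y_1}f_1\cdots\tau_{y_k}f_k)=\operatorname{tr}(\check f_k\cdots\check f_1)+O(e^{-cd}).\tag{4.1}$$
The model is symmetric under reflection in the diagonal, so the same holds with columns in place of rows.

For $k=1$, this shows that $\mu_{N,M}(f)$ is independent of $M$, and also of $N$, up to exponentially small errors. So $\mu_{N,M}$ converges to a translation-invariant Gibbs measure $\mu$, locally uniformly in $z\ne z_c$. For $z<z_c$ the rank of $P$ is one, and (4.1) with $k=2$ gives exponential decay of correlations.

Now let $z>z_c$. Let $E$ be the conditional expectation on the $\sigma$-algebra $\mathcal I$ of $\mathbb L$-invariant events. Averaging each $y_j$ over a large box and using the ergodic theorem, we get
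$$\mu(Ef_1\cdots Ef_k)=\lim_N\operatorname{tr}(\check f_k\cdots\check f_1).\tag{4.2}$$
By (4.1), these quantities are locally uniform limits of torus expectations, so they are continuous in $z$.

For $f_1=\dots=f_k=f$, equation (4.2) says that $Ef$ has the moments of a uniform law on three points, not necessarily distinct. So every event in $\mathcal I$ has probability in $\frac13\mathbb Z$, and $\mathcal I$ has at most three atoms. Let $\sigma_0,\sigma_1$ be the spins at $(0,0)$ and $(1,0)$. Section 6 proves the following.

**Proposition 4.1.** *For $z>z_c$, $\ \mu\big((E\sigma_0-E\sigma_1)^2\big)=\frac23R^2$.*

*Proof of Theorem 1.1(iii).* Since $R>0$, the group $\mathbb Z^2/\mathbb L$ acts nontrivially on $\mathcal I$. There are thus three atoms, permuted cyclically. Conditioning on them gives $\mu_0,\mu_1,\mu_2$. These are Gibbs measures, because invariant events are tail events up to null sets [12]. Their correlations decay exponentially by (4.1) with $k=3$, where the third function selects an atom.

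The point reflection at the origin preserves $\mu$ and acts as an involution on the three atoms, so it fixes one. In that phase two sublattices have equal densities. The mean density is $\rho$, by convexity and differentiability of the pressure. So the densities are $\rho+\frac23R'$ and, twice, $\rho-\frac13R'$. Proposition 4.1 gives $R'=\pm R$.

The quantity $\mu((E\sigma_0-\rho)^3)=\frac2{27}R'^3$ is continuous in $z$, so the sign is constant. For large $z$ we have $R\to1$ and $\rho\le\frac13$, and the minus sign would give a negative density. Hence $R'=R$. ∎

## 5. Uniqueness below the critical activity

A gap on periodic rings does not by itself control other boundary conditions. We first show that boundary conditions which influence the interior are exponentially rare. We then show that no Gibbs measure has enough relative entropy to select them.

Let $z<z_c$, and let $\Lambda$ be a square of $L\times L$ faces, with $L\in6\mathbb Z$. For a boundary configuration $\eta$, let $Z(\eta)$ be the partition function with weights $\mathsf w_1$. Let $\gamma_K^\eta$ be the conditional law of the spins in $K\subset\Lambda$. We consider two choices of $K$:

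(a) a fixed finite set, placed at the centre of $\Lambda$;

(b) the part of the middle row, or column, at distance at least $\delta L$ from $\partial\Lambda$, for fixed $0<\delta<\frac14$.

**Proposition 5.1.** *One has $\|Z\|_2\le e^{o(L)}$. If $m_L$ is the marginal of $\mu_{L,L}$ on $K$, then for large $L$*
$$\sum_\eta Z(\eta)^2\,\|\gamma_K^\eta-m_L\|_1^2\le e^{-cL}.\tag{5.1}$$
*In case (a), $c$ does not depend on the set.*

*Proof.* In case (b) we may take $K$ to lie in a row. Let $F$ be a function of the spins in $K$, with $|F|\le1$. Let $Z_u(F)$ be the partition function with weights $\mathsf w_u$ and with $F$ inserted.

Fix the four corner spins, so that $Z_u(F)$ is a tensor with one index for each side. Let $\|\cdot\|_\otimes$ be the supremum of its modulus on products of four unit vectors.

*Step 1: product vectors.* On the lines $\Re u=0,\frac32$, the box is a product of unitary face operators taking two sides to the other two, up to corner factors. One-row functions enter this product as bounded diagonal matrices. So $\|Z_u(F)\|_\otimes\le C$ on these lines, and hence between them.

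On the homogeneous ring of length $L$, let $\hat F(u)$ be the product of the rows spanned by $K$, with $F$ inserted. Set $F^\circ=F-\operatorname{Tr}P\hat F(u)$. The subtracted term is holomorphic and bounded in the strip.

Take $\Re u=\frac34$. Identifying the top and bottom of $\Lambda$ gives an operator $\mathsf C(F^\circ)$ from the left side to the right side. Gluing $\Lambda$ to its complex conjugate mirror image along both vertical sides gives an operator $\mathsf B(F^\circ)$ from bottom to top. By Cauchy–Schwarz, and by reading one torus in two directions,
$$\|Z_u(F^\circ)\|_\otimes^2\le\|\mathsf B(F^\circ)\|,\qquad\operatorname{Tr}\mathsf B(F^\circ)=\|\mathsf C(F^\circ)\|_2^2 .$$

By (2.2), the rows of $\mathsf B$ are transfer matrices of a balanced ring, up to one bounded diagonal conjugation. This ring has exactly one dominant eigenvalue, because $\operatorname{Tr}\mathsf B(1)=\|\mathsf C(1)\|_2^2\to1$. Applying (3.6) above and below $K$ gives
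$$\|\mathsf B(F^\circ)\|\le C\|\mathsf C(F^\circ)\|_2^2+O(e^{-cL}).$$

Next write $\mathsf C(F^\circ)=\tilde T(u)^j\,\mathsf C_0\,\tilde T(u)^{j'}$, where $\mathsf C_0$ consists of the columns spanned by $K$. In case (a), $\mathsf C_0$ is bounded. In case (b), reading $\operatorname{Tr}\mathsf C_0\mathsf C_0^\dagger$ by rows and using Proposition 3.2 gives $\|\mathsf C_0\|\le L^C$. So (3.6) gives
$$\|\mathsf C(F^\circ)\|_2\le|\operatorname{Tr}\mathsf C(F^\circ)|+O(e^{-cL}).$$
Read by rows, this last trace is $O(e^{-cL})$ by the definition of $F^\circ$.

Thus $\|Z_u(F^\circ)\|_\otimes=O(e^{-cL})$ on $\Re u=\frac34$. The three-lines theorem between $\frac34$ and $\frac32$ carries this to $u=1$, where $\operatorname{Tr}P\hat F(1)=m_L(F)+O(e^{-cL})$. Hence
$$\|Z_1(F-m_L(F))\|_\otimes\le Ce^{-cL},\qquad\|Z_1(1)\|_\otimes\le C.\tag{5.2}$$

*Step 2: each side has small effective dimension.* Fix $\epsilon,A>0$. Take the lowest $kr$ rows of $\Lambda$ and fix their spins on the two vertical sides. These rows form a product $B_k\cdots B_1$ of blocks of $r$ rows.

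Emptying the side columns shows that $\|B_j\|_2^2\le C^r\operatorname{Tr}|\mathsf T|^{2r}$. By (3.5) we can fix $r$ so that $\|B_j\|_2\le e^{\epsilon L/8}$ for large $L$. By Horn's inequality, the $n$-th singular value of the product is at most $\prod_j(\|B_j\|_2/\sqrt n)$. For $n=\lceil e^{\epsilon L/2}\rceil$ this is at most $e^{-k\epsilon L/8}$.

There are boundedly many choices of side spins. The rest of the box has bounded entries, as in Step 1, and so has Hilbert–Schmidt norm at most $C^L$. Taking $k$ large, we obtain a real subspace of dimension at most $e^{\epsilon L}$, independent of $F$. Projecting the bottom index on it changes $Z_1(F)$ by at most $e^{-AL}$ in $\ell^2$ norm. The other three sides are treated in the same way.

*Step 3.* Let $e_\alpha$ be an orthonormal product basis of the tensor product of the four subspaces. It has at most $e^{4\epsilon L}$ elements, so (5.2) gives $\|Z\|_2\le Ce^{2\epsilon L}$.

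For each $\alpha$, apply (5.2) to a suitable function $F$ with values $\pm1$. Summing over the configurations $\omega$ of $K$, we get
$$\sum_\omega\big|\langle e_\alpha,Z_1(1_\omega-m_L(\omega))\rangle\big|\le Ce^{-cL}.$$
So the square root of the left side of (5.1) is at most $Ce^{(4\epsilon-c)L}+C2^{|K|}e^{-AL}$. Choose $\epsilon$ small and $A$ large. ∎

*Proof of Theorem 1.1(ii).* Write $\mathcal H(\cdot|\cdot)$ for relative entropy. We use the inequality
$$\nu(\mathcal B)\le\frac{\mathcal H(\nu|\pi)+\log2}{-\log\pi(\mathcal B)}.\tag{5.3}$$

*Translation-invariant measures.* Let $\nu$ be a translation-invariant Gibbs measure. By (i) and the variational principle [12], its entropy per site plus $\nu(\log\mathsf w_1)$ is zero.

Tile the plane by copies of $\Lambda$, coloured as a chessboard. Reveal the black boxes first and then the white ones. A black box contributes at most $\operatorname{Ent}(\nu_{\partial\Lambda})+\nu(\log Z)$ to entropy plus log-weight. A white box contributes $\nu(\log Z)$. Their sum is therefore nonnegative. With $\pi=Z^2/\|Z\|_2^2$, this says
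$$0\le\mathcal H(\nu_{\partial\Lambda}|\pi)\le\log\|Z\|_2^2=o(L).$$
By (5.1) and (5.3),
$$\nu\big(\|\gamma_K^\eta-m_L\|_1\big)\to0\tag{5.4}$$
in both cases (a) and (b). Case (a) gives $\nu=\mu$.

*Arbitrary measures.* Let $\nu$ be any Gibbs measure, $f$ a local function, and $0<\delta<\frac14$. By (5.4) there is a box size $l$ such that $h=\|\gamma_K^\eta-m_l\|_1$ satisfies $\mu(h)\le\delta$ in case (b), for both orientations.

Every limit of averages of Gibbs measures over growing boxes of translations is translation invariant, and so equals $\mu$. Hence there is $M$ such that, for every Gibbs measure, the mean of $h$ averaged over translations in $[0,M)^2$ is at most $2\delta$.

Centre $\Lambda$ at the origin and let $L\to\infty$. Along $\partial\Lambda$ place boxes of size $l$ with disjoint interiors, whose segments $K$ lie on $\partial\Lambda$ and cover all but $C\delta L$ of its sites. Some translate $\nu'$ of $\nu$ by a vector of $[0,M)^2$ gives $h$ a mean of at most $2\delta$, on average over these boxes. So does $\mu'=\mu_{2L,2L}$.

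Under both measures the segments are conditionally independent given the outside of the small boxes. Every admissible configuration of a segment has conditional probability at least $e^{-Cl}$. Therefore
$$\mathcal H(\gamma_K^\eta|\gamma_K^{\eta'})\le Cl\,\|\gamma_K^\eta-\gamma_K^{\eta'}\|_1\le Cl\,\big(h(\eta)+h(\eta')\big).$$
By convexity, the relative entropy on the union of the segments is at most $C\delta L$. Each remaining site of $\partial\Lambda$ adds at most $C$, because an admissible value has conditional probability at least $c$. So
$$\mathcal H(\nu'_{\partial\Lambda}|\mu'_{\partial\Lambda})\le C\delta L,$$
with $C$ independent of $\delta$.

Now apply case (a) in $\Lambda$, to a set containing the supports of all translates of $f$ by $(-M,M)^2$. Let $\mathcal B=\{\eta:\|\gamma_K^\eta-m_L\|_1>\delta\}$. The torus of $\mu'$ consists of four copies of $\Lambda$, and its normalized partition function tends to $1$. Cauchy–Schwarz between the black and the white copies gives
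$$\mu'(\mathcal B)\le C\|Z1_{\mathcal B}\|_2\,\|Z\|_2^3\le e^{-cL}$$
for large $L$, with $c$ independent of $\delta$. By (5.3), $\nu'(\mathcal B)\le C\delta$. Hence $|\nu(f)-\mu(f)|\le C\delta\|f\|_\infty$ for every $\delta$, and $\nu=\mu$. ∎

## 6. Local height probabilities in the ordered phase

Let $z>z_c$, $N\in3\mathbb Z$ and $N/3\le m\le2N/3$. In a row of faces, fix the spins of two vertical edges:
$$(\sigma_0,\sigma'_0)=(a,b),\qquad(\sigma_m,\sigma'_m)=(c,d).$$
Let $V(u)$ be the open row of $m$ faces $\mathsf w_u$ between these edges. Let $O(u,v)$ be the closed row obtained by completing it with $N-m$ faces $\mathsf w_v$. Define
$$\Phi^{ab,cd}_{N,m}(u,v)=\operatorname{tr}PS^{-1}O(u,v),\qquad\Psi^{ab,cd}_{N,m}(u,v)=\operatorname{tr}P\,V(v)^{\mathsf T}V(u).$$
These are vectors in $\mathbb C^3\otimes\mathbb C^3$, each factor having basis $00,10,01$. By Lemma 3.1 they are uniformly bounded for $0\le\Re u,\Re v\le\frac32$. They have period $15i\ell$ in each variable, and $\Psi$ is symmetric in $u,v$.

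**Lemma 6.1.** *As $N\to\infty$ with $m$ fixed modulo $3$, these functions converge in the open strips. The limits have the form $\Phi_m(u-v)$ and $\Psi_m(u+v)$, and*
$$\Phi_m^{ab,cd}(s)=\Phi_{-m}^{cd,ab}(-s),\qquad\varphi^{c-d}\Psi_m^{ab,cd}(s)=\varphi^{a-b}\Psi_{-m}^{cd,ab}(3-s).\tag{6.1}$$

*Proof.* Take $M\in3\mathbb Z$ comparable to $N$. For $\Re u=\Re v=1$, replace $PS^{-1}$ by $\mathsf T^{M-1}$ and read the resulting torus by columns:
$$3\Phi^{ab,cd}_{N,m}(u,v)\approx\operatorname{Tr}\big(\Pi_{ab}A_v^{N-m}\Pi_{cd}A_u^m\big).$$
Here $A_u$ is $\tilde T(1)$ on a ring of $M$ sites with one direct inhomogeneity $1-u$. The projections $\Pi$ fix the spins of that edge.

By (3.6), the right side depends only on $M$ and on $m$ modulo $3$, up to exponentially small errors. This gives convergence on these lines, and Vitali's theorem gives it everywhere.

Since $\zeta^3=1$, (3.6) also gives $A_u^{\dagger m}\approx A_u^{N-m}$. Conjugating the trace therefore yields
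$$\Phi_m(2-u,2-v)=\Phi_m(v,u).$$

For $\Re u=\Re v=\frac12$, replace $PS^{-1}$ by $(\mathsf T^\dagger)^{M+1}$ and reflect the torus in a horizontal line. By (2.2), the columns now have one crossed inhomogeneity, $2+u$ or $2+v$. The same argument yields
$$\Phi_m(1-u,1-v)=\Phi_m(v,u).$$
Both identities extend analytically. So $y\mapsto\Phi_m(u+y,v+y)$ has periods $1$ and $15i\ell$, and is constant. The first relation in (6.1) comes from rotating the ring.

For $\Psi$, take $\Re u=1$ and $\Re v=\frac12$, and replace $P$ by $\mathsf T^M$. By (2.2),
$$3\Psi_{N,m}^{ab,cd}(u,v)\approx(-\sqrt\varphi)^{a-b-c+d}\operatorname{Tr}\big(\iota_{ab}B^{N-m}\iota_{cd}^\dagger A^m\big).$$
Here $B$ is the homogeneous matrix on $M$ sites, and $A$ has two more edges, with inhomogeneities $1-u$ and $2+v$. The map $\iota_{ab}$ projects a marked spin on the value $a$ and replaces it by the path $a,b,a$. Conjugating as before gives
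$$\Psi_m^{ab,cd}(2-u,1-v)=\varphi^{a-b-c+d}\,\Psi_{-m}^{cd,ab}(u,v).$$
With the symmetry in $u,v$, this shows that $y\mapsto\Psi_m(u+y,v-y)$ has period $1$. It is therefore constant, and (6.1) follows. ∎

We shall compare $\Phi$ and $\Psi$ at $v=0$, which lies on the boundary of the strip.

**Lemma 6.2.** *On the range of $P$, an open row with small parameter $v>0$ differs from its value at $v=0$ by $O(\sqrt v)$, uniformly in its length and in $N$.*

*Proof.* Apart from one end face and a relabelling of sites, the row is $U(v)=\kappa(v)^{-k}X_1(v)\cdots X_k(v)$. This matrix is unitary for $\Re v=0$. So Lemma 3.1 and the three-lines theorem give $\|U(v)\|\le e^{C\Re v}$.

By translation invariance and Proposition 3.1,
$$\operatorname{tr}PU'(0)=\tfrac kN\operatorname{tr}PS^{-1}\tilde T'(0)\approx0.$$
The harmonic function $1-\Re\big(e^{-Cv}\operatorname{tr}PU(v)\big)$ is thus nonnegative, vanishes at $0$, and has bounded normal derivative there. By Harnack's inequality it is $O(v)$ for small $v>0$. Hence $\|(U(v)-1)P\|^2=O(v)$. ∎

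The convergence in Lemma 6.1 therefore extends to $v=0$, and to $u=v=0$.

At $v=0$ every face $\mathsf w_v$ identifies two spins. Isolating the last face of $V(u)$ gives the exact identity
$$\Psi_{N,m}^{ab,cd}(u,0)=\sum_e\mathsf w_u(e,d|c,c)\,\Phi_{N,m-1}^{ab,ec}(u,0).\tag{6.2}$$
Define a $3\times3$ matrix by
$$(\mathsf R(u)F)_{cd}=\varphi^{c-d}\sum_e\mathsf w_u(e,d|c,c)\,F_{ec}.$$
Its determinant is $[u][2+u]^2/\kappa(u)^3$, so it is invertible near $\Re u=\frac32$.

Since $\Psi_m$ is holomorphic across that line, (6.1) and (6.2) continue $\Phi_m$ to a neighbourhood of $|\Re s|\le\frac32$. Near $\Re s=-\frac32$ they give
$$\Phi_{m+1}(s+3)=\big(\mathsf R(-s)\otimes\mathsf R(s+3)^{-1}\big)\,\Phi_m(s).\tag{6.3}$$
Appendix B proves the following.

**Proposition 6.1.** *There are holomorphic functions $F_j:\{|\Re s|<2\}\to\mathbb C^3$, $j\in\mathbb Z/3\mathbb Z$, forming a basis at each point, such that*
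$$F_{j+1}(s+3)=\mathsf R(-s)F_j(s),\qquad F_j(s+5i\ell)=\omega^jF_j(s),$$
*where $\omega$ is a primitive cube root of unity. The components of each $F_j(0)$ sum to $1$. The three differences $F_j(0)_{10}-F_j(0)_{01}$ are $0$, $R$ and $-R$.*

*Proof of Proposition 4.1.* Expand
$$\Phi_m(s)=\sum_{j,k}c^m_{jk}(s)\,F_j(s)\otimes F_k(-s).$$
The coefficients are holomorphic and $15i\ell$-periodic. By (6.3), $c^{m+1}_{j+1,k-1}(s+3)=c^m_{jk}(s)$. They extend to entire doubly periodic functions, so they are constants.

The function $\Phi_0$ has period $5i\ell$, which forces $c^0_{jk}=c_j\delta_{jk}$. Hence
$$\Phi_m(0)=\sum_jc_j\,F_{j+m}(0)\otimes F_{j-m}(0).$$
On the other hand, $\Phi_m(0)$ is the limiting law of $(\sigma_0,\sigma_1;\sigma_m,\sigma_{m+1})$ on the torus. Its first marginal $\sum_jc_jF_{j+m}(0)$ is a probability vector that does not depend on $m$. So $c_j=\frac13$ for every $j$.

For $m\equiv0$, the mean of $(\sigma_0-\sigma_1)(\sigma_m-\sigma_{m+1})$ therefore tends to $\frac23R^2$. By (4.2) and the column version of (4.1), it also tends to $\mu((E\sigma_0-E\sigma_1)^2)$. ∎

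## 7. Conclusion

The value $(11+5\sqrt5)/2$ is the exact threshold between uniqueness and coexistence for the hard-core gas on the triangular lattice, and Baxter's formulas describe its infinite-volume measures on both sides. The analyticity usually assumed in such computations follows here from unitarity, crossing and the maximum principle at finite size.

Two questions are not settled by this paper. We do not describe the Gibbs measures at $z=z_c$, where our gap estimate degenerates. For $z>z_c$, we do not show that $\mu_0,\mu_1,\mu_2$ are the only extremal Gibbs measures.

## Appendix A. Theta functions and useful identities

The addition formula gives
$$[2+u][2-u]-\varphi[u]^2=\varphi^2g(u).\tag{A.1}$$
Put $a_1=[1]'/[0]'$ and $a_2=[2]'/(\varphi[0]')$. Differentiating (A.1) at $u=1$ and $u=2$ gives
$$3a_1+a_2=\varphi^2,\qquad a_1-3a_2=\varphi^{-3}.\tag{A.2}$$
By an identity of Ramanujan [7],
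$$\frac{d\log\varphi}{dt}=\frac{\sqrt5}t\sum_{k\ge1}\Big(\frac k5\Big)\frac{t^k}{(1-t^k)^2}=\sqrt5\,\frac{Q(t^5)^5}{Q(t)}>0 .$$
At $t=0$, $\varphi$ is the golden ratio and $z=z_c$.

Let $E_p(w)=\prod_{n\ge0}(1-wx^{pn})(1-x^{pn+p}/w)$. Jacobi's imaginary transformation gives the following forms of $[u]$. In each case we also define a function $e(u)$.

- For $t>0$, put $x=e^{-2\pi/\ell}$ and $\theta_p(u)=x^{u^2/2p-u/2}E_p(x^u)$. This function is odd, and $\theta_p(u+p)=-\theta_p(u)$. Then
$$[u]=\frac{\theta_5(u)}{\theta_5(1)},\qquad e(u)=\frac{\theta_3(1+u)}{\theta_3(1-u)}.$$
- For $t<0$, put $x=-e^{-\pi/\ell}$ and $w=|x|^{2u}$. Then
$$[u]\propto|x|^{2u^2/5-u}E_5(w),\qquad e(u)=\frac{E_6(xw)E_6(x^2w)}{w\,E_6(x/w)E_6(x^2/w)}.$$

These formulas give the parametrization of $z$ in Section 1, and show that $z$ runs from $0$ to $\infty$. Define
$$\kappa(u)=\frac{[1-u][2+u]}{[2-u]}\,e(u).$$
From $E_p(x^pw)=E_p(1/w)=-E_p(w)/w$ we get
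$$e(u)e(-u)=1,\qquad e(u+3)=e(u),\qquad e(u)e(u+1)e(u+2)=-1,$$
and these imply (2.3). The other properties stated in Section 2 are read off from the products. In the strip, the zero of $[1-u]$, and for $t<0$ that of $[2+u]$, cancel against the poles of $e$.

For $t>0$ we also use Ramanujan's identity [7] $z-11-1/z=Q(x)^6/(xQ(x^5)^6)$. Together with $[0]'=-x^{2/5}Q(x^5)^2G\log x$, it gives
$$\varphi^{-1}([0]')^2\,(z-11-1/z)=(\log x)^2\,Q(x)^5/Q(x^5).\tag{A.3}$$
Finally, the cubic theta functions
$$\mathsf a(x)=1+6\sum_{k\ge1}\Big(\frac k3\Big)\frac{x^k}{1-x^k},\qquad\mathsf b(x)=\frac{Q(x)^3}{Q(x^3)},\qquad\mathsf c(x)=3x^{1/3}\frac{Q(x^3)^3}{Q(x)}$$
satisfy [8]
$$\mathsf a(x)=\mathsf a(x^3)+2\mathsf c(x^3),\qquad\mathsf b(x)=\mathsf a(x^3)-\mathsf c(x^3).\tag{A.4}$$

## Appendix B. Solution of the difference equation

We prove Proposition 6.1. The solutions will be
$$F_j(s)\propto f(s)\,D(s)^{-1}p(s-3j),\tag{B.1}$$
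where $f$ is a scalar, $D$ is a matrix solution of the adjoint equation, and $p$ has period $9$.

### B.1 The scalar factor

In the basis $00,10,01$,
$$\mathsf R(-s)=\frac{[s+3]}{\kappa(-s)}\,\mathsf A(s),\qquad\mathsf A(s)=\frac1{[s+3]}\begin{pmatrix}[s+2]/\varphi&[1-s]&0\\0&0&[s+3]\\ [1-s]/\varphi&[1+s]/\varphi&0\end{pmatrix}.$$
The function
$$f(s)=\frac{x^{s^2/9}\,g(s)}{\theta_3(1+s)\theta_3(1-s)}\prod_{j,k\ge0}\prod_\pm\frac{1-x^{2\pm s+3j+3k}}{1-x^{4\pm s+3j+3k}}$$
is holomorphic and zero-free for $|\Re s|<2$. Telescoping the product gives $f(s+3)/f(s)=[s+3]/\kappa(-s)$. Moreover $x^{s^2/45}f(s)$ is $i\ell$-periodic.

### B.2 The adjoint equation

To a function $\beta$ associate the row vector $(\alpha(s),\beta(s),\beta(s+3))$, where
$$\alpha(s)=\frac{[s]\beta(s-3)+\varphi^{-1}[s+3]\beta(s+3)}{[s+1]}.$$
Two components of the equation $D(s+3)\mathsf A(s)=D(s)$ then hold by definition. By (A.1), the third is
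$$[1-s]\,\alpha(s)=\varphi^{-1}[s+2]\beta(s)-[s]\beta(s+6).$$
If $\beta(3-s)=\pm\beta(s)$, this says exactly that $\alpha(-s)=\pm\alpha(s)$.

Take
$$\beta_2=[s][s+2],\qquad\beta_1=[s+1]^2-\frac{2a_1}\varphi\beta_2,\qquad\beta_3=\varepsilon\beta_1'+\tfrac25\big(s-\tfrac32\big)\beta_2,$$
with $\varepsilon=15\varphi^2/\big([0]'(z-11-1/z)\big)$. Then $\beta_1'(0)=\beta_1'(-1)=0$. By (A.2),
$$\beta_1'(1)=2[0]'(a_2^2+4a_1a_2-a_1^2)=\frac{2[0]'}{25\varphi}(z-11-1/z)=\frac{6\varphi}{5\varepsilon}.$$
The functions $\beta_1,\beta_2$ are even about $\frac32$, and $\beta_3$ is odd about $\frac32$. Also $\beta_3(s+5)=\beta_3(s)+2\beta_2(s)$. These facts give the following values.

| $s$ | $-5$ | $-4$ | $-3$ | $-2$ | $-1$ | $0$ | $1$ | $2$ | $3$ | $4$ |
|---|---|---|---|---|---|---|---|---|---|---|
| $\beta_3$ | $0$ | $-\varphi$ | $-3\varphi$ | $0$ | $1$ | $0$ | $\varphi$ | $-\varphi$ | $0$ | $-1$ |

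Let $D$ be the matrix whose rows $D_1,D_2,D_3$ correspond to $\beta_1,\beta_2,\beta_3$. Under $s\to s+i\ell$, apart from multipliers common to the three rows, $D_1$ and $D_2$ are unchanged and
$$D_3\to D_3-\tfrac{4\pi i}5\,\varepsilon D_1+\tfrac{2i\ell}5D_2.\tag{B.2}$$

Each $\alpha_k$ is entire, because $\beta_k(2)=\beta_k(-4)$. The functions $\alpha_1,\alpha_2$ have the multipliers of $[s]^2$, and all such theta functions are even. It follows that $\alpha_3(s)+\alpha_3(-s)$ has these multipliers too. The table gives $\alpha_3(0)=0$ and $\alpha_3(\pm2)=\pm1$. This sum thus has too many zeros, and it vanishes. Hence $D(s+3)\mathsf A(s)=D(s)$.

The table also gives
$$D_1(0)=(1,1,1),\qquad D_2(0)=D_3(0)=0,\qquad D_3(\pm1)=\pm D_2(\pm1),\tag{B.3}$$
$$D_2'(0)=\varphi[0]'\,(0,1,-1),\qquad D_3'(0)=\beta_3'(0)\,(1,1,1)-3\varphi[0]'\,(1,0,0).\tag{B.4}$$
So $\det D$ has a zero of order exactly two at $0$.

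Since $\det\mathsf A=-[s]/[s+3]$, the function $\det D/[s]$ is antiperiodic under shifts by $3$ and by $5$, and hence by $1$. It is a theta function of order five. So in $|\Re s|<2$, modulo $i\ell$, the only other zeros of $\det D$ are simple zeros at $\pm1$.

Consequently (B.1) is holomorphic in this strip if $p=(p_1,p_2,p_3)^{\mathsf T}$ is entire, transforms as in (B.2) up to a scalar, and satisfies
$$p_2=p_3=0\ \text{ on }3\mathbb Z,\qquad p_3=\pm p_2\ \text{ on }\pm1+3\mathbb Z.\tag{B.5}$$

### B.3 The periodic vector

Let $\vartheta=\theta_9/\theta_9(3)$. For $k\in\mathbb Z/3\mathbb Z$ put
$$y_k=(-1)^k\vartheta(s+3k),\qquad U_k=\frac{y_k^3}{y_0y_1y_2},\qquad L_k=\frac{y_k'}{y_k},\qquad L=\sum_kL_k=\frac{\theta_3'}{\theta_3}.$$
Comparing multipliers gives, with $n=-\vartheta'(0)$ and a constant $h$,
$$\sum_kU_k=3h,\qquad L_{k+1}-L_{k+2}=n(U_k-h),\qquad\sum_ky_k^2y_{k+1}\propto\theta_3(s+1).\tag{B.6}$$
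In particular $L_0(3)=-nh/2$. The products give
$$n=\tfrac13\mathsf c(x^3)\log x,\qquad nh=\tfrac13\mathsf a(x^3)\log x,\qquad L(-1)=\tfrac16\mathsf a(x)\log x.$$
By (A.4),
$$L(-1)=\tfrac12n(h+2),\qquad n(h-1)=\tfrac13\mathsf b(x)\log x\ne0.\tag{B.7}$$

Write $U=U_0$, and set
$$A=U+U^{-1}-2h,\qquad B=L_0\,(2U-U^{-1}-h)+L\,(U^{-1}-h).$$
The function $A$ is even and elliptic. The function $B$ is odd and $9$-periodic, with $B(s+i\ell)=B(s)-\frac{4\pi i}9A(s)$.

At $0$, $B$ has at most a simple pole, because $L-L_0=O(s)$. At $3$ its residue is $-2L_0(3)/n-h=0$.

For $s\equiv-1\pmod3$, the last relation in (B.6) gives $U_1=-1/(1+U)$ and $U_2=-1-1/U$. Hence
$$U^3-3hU^2-3(h+1)U-1=0,\qquad3L_0=n\big(U-2U^{-1}-1-\tfrac52h\big).$$
Substituting in $B$ and reducing by the cubic, we find at these points
$$\frac{3B}n=2U^2+\frac2{U^2}-(2+6h)U+\frac{4+6h}U+h^2-2h-5=(h-1)^2.$$

Put $C_3=-3/(n(h-1)^2)$ and $C_1=5C_3/(9\varepsilon)$, and define
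$$p_2=y_0^2y_1y_2,\qquad p_3=C_3\,p_2B,\qquad p_1=p_2\Big(C_1A+\frac\ell{2\pi\varepsilon}\Big).$$
By the above, $p$ is entire and $9$-periodic, transforms as in (B.2) up to a scalar, and satisfies (B.5).

So (B.1) defines holomorphic solutions of $F_{j+1}(s+3)=\mathsf R(-s)F_j(s)$. The Gaussian factors of $f$, $D^{-1}$ and $p$ cancel, since $-\frac1{45}-\frac15+\frac29=0$. What remains of $F_j$ is $x^{-4js/3}$ times a $5i\ell$-periodic function. This gives the multipliers $\omega^j$.

### B.4 Independence and values at the origin

Let $\Delta(s)=\det(p(s),p(s-3),p(s-6))$. We check that $\Delta(\frac92)\ne0$. At $s=\frac92$ we have $U_1=U_2=v\in\mathbb R$ and $U_0=v^{-2}$, with
$$3(h-1)=(v-1)^2(2v+1)/v^2\neq0.$$
By parity, $\Delta(\frac92)$ is a nonzero multiple of the product of
$$A(\tfrac92)-A(\tfrac32)=\frac{(v-1)^2(v^2+v+1)}{v^2}\qquad\text{and}\qquad B(-\tfrac32)=\frac{n(1-v^3)(v-1)(2v+1)^2}{9v^4}.$$
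Neither factor vanishes.

Thus $\Delta$ is a nonzero theta function with four zeros modulo $3$ and $i\ell$. Since $\det(F_0,F_1,F_2)\propto f^3\Delta/\det D$ is holomorphic, these are exactly the four zeros of $\det D$. So the $F_j$ form a basis throughout $|\Re s|<2$.

On $3\mathbb Z$ we have $p_2A=1$, so $p_1=C_1$ there. Normalize (B.1) by dividing by $C_1f(0)$. By (B.3), the components of each $F_j(0)$ then sum to $1$. By (B.4),
$$F_j(0)_{10}-F_j(0)_{01}=\frac{p_2'(-3j)}{C_1\varphi[0]'}.$$
Here $p_2'(0)=0$ and $p_2'(\pm3)=\mp n$. The three differences are therefore $0$ and, by (A.3) and (B.7),
$$\pm\frac{9\varphi\,n^2(h-1)^2}{([0]')^2\,(z-11-1/z)}=\pm\,\mathsf b(x)^2\,\frac{Q(x^5)}{Q(x)^5}=\pm\frac{Q(x)Q(x^5)}{Q(x^3)^2}=\pm R.$$
This proves Proposition 6.1. ∎
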